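\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Edir}{E^{\mathrm{dir}}}
\newcommand{\tB}{{\widetilde B}}
\newcommand{\new}{{\mathrm{new}}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\up}{up}

\begin{document}

\title[Near-Ramanujan Covers of Bounded Degree]
{Near-Ramanujan Covers of Bounded Degree over Arbitrary Base Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

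\begin{abstract}
Hall, Puder, and Sawin showed that every loopless graph has a cover of each
degree $n$ whose new eigenvalues are at most $\rho$, the spectral radius of its
universal cover. They left open whether these eigenvalues can also be kept
above $-\rho$. We settle the asymptotic form of this question.

Our first main result is that for $n\ge n_0(d,\ep)$, every graph of maximum
degree at most $d$ has a cover of degree $n$ whose new eigenvalues lie in
$[-\rho-\ep,\rho+\ep]$. Here $n_0$ does not depend on the number of vertices,
and in this range random covers can fail. The cover can be chosen with large
girth, and with new spectrum within Hausdorff distance $\ep$ of the spectrum of
the universal cover.

Our second main result extends the first to all operators of finite range with
matrix weights. It gives strongly convergent extensions of arbitrary finite
actions of a free group, with degrees that grow as slowly as one likes.
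\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the following problem: given $n$, how small can one make
the new eigenvalues of a degree $n$ cover of an \emph{arbitrary} graph $B$?
The natural target is $\rho(B)$, the spectral radius of the universal cover,
which equals $2\sqrt{d-1}$ when $B$ is $d$-regular.

Bilu and Linial \cite{BL} conjectured that for $n=2$ and regular $B$, the new
eigenvalues can be placed in $[-\rho(B),\rho(B)]$. Marcus, Spielman, and
Srivastava \cite{MSS1} obtained one of the two inequalities. Hall, Puder, and
Sawin \cite{HPS} extended this to every $n$, and asked when both can be
guaranteed. For $n=2$ the two-sided statement is now known to be false
\cite{Xu,Bei1}. We prove that it holds up to an error that tends to zero as
$n\to\infty$, uniformly over all graphs of a given maximum degree. We do not
determine whether the error can be removed for a fixed $n\ge3$.

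Our argument resembles an idea of Friedman and Kohler \cite{FK}, which has its
origin in \cite{Fr91}. They sort non-backtracking walks by the multiplicity
with which each edge of a fixed skeleton is traversed. A count of walks then
becomes a convolution of a structured term, which comes from multiplicity one,
and a term of small growth rate. Convolving with the small term changes the
coefficients of the structured term, but not its exponential rates.

We work with a single cover, with no averaging and no expansion in
$1/n$. The analogue of the skeleton is a sparse set of edges that we intend to rewire, and the
walk counts are operators. We split each of them into a part that grows as it
does on the universal cover, and a part that may be large but has very small
rows. The solution of the Kadison--Singer problem \cite{MSS2} lets us choose the
edges so that the large parts respond to the rewiring as they would on
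average, with no loss depending on the size of $B$. For walks of length $j$,
the convolution of the large parts then gives a gain proportional to $j$, while
the other convolutions give a loss that is bounded in $j$. Hence any cover of
large girth that is far from optimal can be improved.

We fix our terminology in Section~\ref{se_defs}. In Section~\ref{se_main} we
state our theorems and compare them with earlier work.
Section~\ref{se_formula} gives the formula on which the proofs rest.
Section~\ref{se_outline} reduces the theorem on non-backtracking walks to three
independent lemmas, and Sections~\ref{se_supply}--\ref{se_descent} complete its
proof. The other theorems are deduced from it in
Sections~\ref{se_radius_one} and~\ref{se_final}.

\section{Review of Definitions}\label{se_defs}

\subsection{Basic Notation}

We write $[n]=\{1,\ldots,n\}$. Norms of vectors are Euclidean, and norms of
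matrices are operator norms. For self-adjoint operators, $T\preceq T'$ means
that $T'-T$ is positive semidefinite, and $\lambda_{\max}(T)=\max\Spec(T)$.

\subsection{Graphs, Covers, and New Functions}

A \emph{graph} $B$ has a finite nonempty vertex set $V_B$, a finite set of
directed edges $\Edir_B$, tail and head maps $t,h$, and a fixed-point-free
involution $\iota$ of $\Edir_B$ with $t\iota=h$. An \emph{edge} is a pair
$\{e,\iota e\}$. The degree of $v$ is the number of directed edges with tail
$v$. Loops and parallel edges are allowed, and count as cycles of length $1$
and $2$. The \emph{girth} is the least length of a cycle. The distance between
two edges is the least distance between their endpoints. A walk
$e_1,\ldots,e_j$ is \emph{non-backtracking} if $e_{i+1}\ne\iota e_i$ for all
$i$; a vertex is a walk of length zero.

A \emph{cover of degree $n$} of $B$ is given by permutations $\sigma(e)$ of
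$[n]$, for $e\in\Edir_B$, with $\sigma(\iota e)=\sigma(e)^{-1}$. It is the graph
$G$ with
$$
V_G=V_B\times[n],\quad \Edir_G=\Edir_B\times[n],\quad t(e,i)=(te,i),\quad
\iota_G(e,i)=(\iota e,\sigma(e)i).
$$
Note that the first three items do not depend on $\sigma$. The
\emph{universal cover} $\tB$ is the disjoint union of the universal covering
trees of the components of $B$. We write $A_G$ for the adjacency operator, and
$\rho(B)=\|A_\tB\|$. A function on the vertices, edges, or walks of $B$ is also
regarded as a function on those of any cover.

A $\C^k$-valued function on $V_G$ or $\Edir_G$ is \emph{old} if it is constant on
each fibre, and \emph{new} if it sums to zero on each fibre. The old and new
functions are orthogonal complements.

\subsection{Local Operators and Hashimoto Operators}

In the next two definitions $G$ is a finite cover of $B$, or $G=\tB$.

\begin{definition}
A \emph{local operator} on $B$ of \emph{radius} $R$ and \emph{dimension} $k$ is a
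function $p$ that assigns a $k\times k$ matrix, its \emph{weight}, to each
non-backtracking walk in $B$ of length at most $R$. It acts on
$\ell^2(V_G;\C^k)$ by
$$
(p_Gf)(x)=\sum_\omega p(\omega)f(\text{last vertex of }\omega),
$$
summed over the non-backtracking walks $\omega$ from $x$ of length at most $R$.
\end{definition}

Sums, products, and adjoints of local operators are local operators.

\begin{definition}
Let $c$ assign a $k\times k$ matrix to each element of $\Edir_B$. The
\emph{Hashimoto operator with weights $c$} acts on $\ell^2(\Edir_G;\C^k)$ by
\begin{equation}\label{eq_X}
(X_Gf)(e)=c(e)\sum_{te'=t\iota_Ge,\ e'\ne\iota_Ge}f(e').
\end{equation}
\end{definition}

Since walks lift uniquely, these operators commute with pulling functions back
along covering maps, and with summing over fibres. So for finite $G$ they
preserve both the old and the new functions. A superscript ``new'' denotes the
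restriction to the new functions.

\section{The Main Theorems}\label{se_main}

We begin with the statement about adjacency eigenvalues.

\begin{theorem}\label{th_adj}
For any $d,g\in\N$ and $\ep>0$ there is an $n_0$ such that the following holds.
For every graph $B$ of maximum degree at most $d$ and every $n\ge n_0$, there is
a cover $G$ of degree $n$ and girth at least $g$ such that the Hausdorff distance
between $\Spec(A_G^\new)$ and $\Spec(A_\tB)$ is at most $\ep$. In particular,
$$
\|A_G^\new\|\le\rho(B)+\ep .
$$
\end{theorem}

The point is that $n_0$ does not depend on $B$. For instance, the theorem can be
applied again to $G$ with the same $n$, and so on. This gives an infinite tower
over $B$, with steps of one fixed degree, in which every eigenvalue not
inherited from $B$ is within $\ep$ of $\Spec(A_\tB)$.

For fixed $B$ and $n\to\infty$, a random cover has the spectral property in
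Theorem~\ref{th_adj}. The bound $\rho(B)+\ep$ in this setting is the relativized
Alon conjecture of \cite{Fr03}. It was proved for regular $B$ in
\cite{FK14,Bor}, and in general, with Hausdorff convergence, by Bordenave and
Collins \cite{BC}. Quantitative versions such as \cite{BC2} let $B$ grow with
$n$. However, no theorem on uniformly random covers can be uniform in $B$.
Indeed, fix $n\ge2$ and $d\ge4$, and let $B$ be $d$-regular with very many
disjoint copies of $K_{d+1}$ minus an edge. With high probability, all the
permutations on some copy are the identity. Then
$\|A_G^\new\|\ge d-2/(d+1)>2\sqrt{d-1}$.

The two-sided bounds known to us that hold for all $B$ with $n$ fixed come from
$n=2$, and extend by iteration to powers of $2$. The bound
$O(\sqrt{d\log^3d})$ of \cite{BL} was improved to $C\sqrt{d-1}$ with
$C=2\sqrt2$ in \cite{RS}, $C=(3+\sqrt5)/2$ in \cite{LZ}, $C=1+\sqrt2$ in
\cite{Bei1}, and $C=\sqrt5$ in \cite{Bei2}. Theorem~\ref{th_adj} gives any
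$C>2$ for every large fixed $n$. Lemma~\ref{le_lower} shows that its conclusion
is optimal for covers of large girth.

The next theorem is more general.

\begin{theorem}\label{th_local}
For any $d,g,k,R,q\in\N$ and $\ep>0$ there is an $n_0$ such that the following
holds. Let $B$ have maximum degree at most $d$. Let $p_1,\ldots,p_q$ be local
operators on $B$ of radius $R$ and dimension $k$, with weights of norm at most
$1$. For every $n\ge n_0$ there is a cover $G$ of degree $n$ and girth at least
$g$ such that
$$
\Bigl|\,\|(p_i)_G^\new\|-\|(p_i)_\tB\|\,\Bigr|\le\ep\qquad\text{for all }i\in[q].
$$
\end{theorem}

\begin{corollary}\label{co_free}
Let $\mathbb F$ be a finitely generated free group, let $\Omega_1,\Omega_2,\ldots$
be any nonempty finite $\mathbb F$-sets, and let $n_i\to\infty$. There are
$\mathbb F$-sets $\Omega_i'$ with equivariant $n_i$-to-one maps
$\Omega_i'\to\Omega_i$ such that, for every $z\in\C[\mathbb F]$, the norm of $z$ on
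$\ell^2(\Omega_i')\ominus\ell^2(\Omega_i)$ tends to its norm on $\ell^2(\mathbb F)$.
\end{corollary}

When each $\Omega_i$ is a point, this is the existence of strongly convergent
permutation representations, proved in \cite{BC}.

All these results follow from the next theorem. It says that the growth rate of
weighted non-backtracking walks on the universal cover can be almost attained
on the new functions.

\begin{theorem}\label{th_hash}
For any $d\in\N$, $C\ge1$, and $0<\nu<\mu$ there is a $C'$, and for any
$k,g\in\N$ there is then an $n_0$, such that the following holds. Let $B$ have
maximum degree at most $d$. Let $X$ be a Hashimoto operator with $k\times k$
weights of norm at most $C$, such that
$$
\|X_\tB^j\|\le C\nu^j\qquad\text{for all }j\ge0 .
$$
For every $n\ge n_0$ there is a cover $G$ of degree $n$ and girth at least $g$
with
$$
\|(X_G^\new)^j\|\le C'\mu^j\qquad\text{for all }j\ge0 .
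$$
\end{theorem}

In Section~\ref{se_radius_one} it will matter that $C'$ is independent of $k$.

\section{The Multiplicity-One Formula}\label{se_formula}

Fix $B$, $n$, and the weights $c$. Let $\cN$ be the space of new functions on
$\Edir_B\times[n]$, which is the same for all covers of degree $n$.

\begin{definition}
A \emph{switch} $s$ in a cover $G$ is a pair of distinct edges over the same edge
of $B$, say those containing $(e,i)$ and $(e,i')$. To \emph{perform} it is to
replace $\sigma(e)$ by $\sigma(e)\circ(i\ i')$, and $\sigma(\iota e)$ by the inverse
of this permutation. We let $Q_s$ be the orthogonal projection onto the span of
the functions
$$
\bigl(1_{(e,i)}-1_{(e,i')}\bigr)\otimes u,\qquad
\bigl(1_{\iota_G(e,i)}-1_{\iota_G(e,i')}\bigr)\otimes u,\qquad u\in\C^k .
$$
It has rank $2k$, and its range lies in $\cN$. A set $S$ of switches is
\emph{$L$-separated} if the $2|S|$ edges involved are at pairwise distance greater
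than $L$.
\end{definition}

\begin{lemma}\label{le_formula}
Let $G$ have girth greater than $L$, and let $G'$ be obtained by performing an
$L$-separated set $S$ of switches. Put $Q=\sum_{s\in S}Q_s$. Then $Q$ is an
orthogonal projection, and
\begin{equation}\label{eq_formula}
X_{G'}^j=X_G^j-2\sum_{i=0}^{j-1}X_G^i\,Q\,X_G^{j-i}\qquad(1\le j\le L).
\end{equation}
\end{lemma}

\begin{proof}
The $Q_s$ have disjoint supports, so $Q$ is a projection. Let $w$ be the
permutation of $\Edir_B\times[n]$ that, for each switch in $S$, exchanges $(e,i)$
with $(e,i')$ and $\iota_G(e,i)$ with $\iota_G(e,i')$. It acts on functions as
$1-2Q$. We have $\iota_{G'}=\iota_G\circ w$, and $w$ preserves fibres, so
\eqref{eq_X} gives
$$
X_{G'}=(1-2Q)X_G .
$$
A non-backtracking walk in $G$ of length at most $L$ cannot use an edge twice, by
the girth assumption. It cannot use two different edges of the switches, by
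separation. Hence $QX_G^mQ=0$ for $1\le m\le L-1$. So on expanding
$((1-2Q)X_G)^j$, every term with two or more factors $Q$ vanishes.
\end{proof}

If $Q$ were a small scalar $\alpha$, the right-hand side of \eqref{eq_formula} would
be $(1-2\alpha j)X_G^j$. Of course $Q$ is a projection. Our aim is to make it
behave like a scalar on the subspaces where the powers of $X_G$ are large.

\section{Outline of the Proof of Theorem~\ref{th_hash}}\label{se_outline}

\subsection{The Large and Small Parts of a Walk Count}

Assume the hypotheses of Theorem~\ref{th_hash}. Divide the weights by
$\mu'=(\nu+\mu)/2$; we keep this normalization until the proof of the theorem in
Section~\ref{se_descent}. Set
$$
K=\max(1,dC/\mu'),\qquad \beta_j=C(\nu/\mu')^j,\qquad
\beta=\sum_{j\ge0}\beta_j\ge1 .
$$
Then $\|X_G\|\le K$ for every cover, and $\|X_\tB^j\|\le\beta_j$.

Fix $L\in\N$ and a cover $G$, and write $X=X_G^\new$. For $0\le j\le L$, let $P_j$
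and $P_j'$ be the projections onto the spans of the right and left singular
vectors of $X^j$, respectively, with singular value greater than $2\beta_j$. Then
\begin{equation}\label{eq_split}
X^j=Y_j+Z_j,\qquad Y_j=P_j'X^jP_j,\qquad Z_j=(1-P_j')X^j(1-P_j),
\end{equation}
where $\|Y_j\|\le\|X^j\|$ and $\|Z_j\|\le2\beta_j$. Note that $Y_0=0$.

Let $\cV$ be the following list of $M=2L(L+2)$ contractions of $\cN$:
$$
P_j,\qquad P_j',\qquad \frac{Z_mP_j}{2\beta_m},\qquad\frac{Z_m^*P_j'}{2\beta_m}
\qquad(1\le j\le L,\ 0\le m\le L).
$$
For an operator $V$ on $\cN$, extended by zero on the old functions, let
$\row(V)$ be the maximum of $\|V^*\phi\|$ over the standard basis vectors $\phi$ of
$\ell^2(\Edir_G;\C^k)$.

\subsection{Three Lemmas}

The first lemma says that the large parts are thinly spread. Its proof is short,
and we give it here.

\begin{lemma}[The Small Rows Lemma]\label{le_rows}
For each $\eta>0$ there is a $g_0$, depending only on $\eta,L,d,k,C,\nu,\mu$, such
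that if $G$ has girth at least $g_0$, then $\row(V)\le\eta$ for all $V\in\cV$.
\end{lemma}

\begin{proof}
Let $\ell\in\N$, let $\phi$ be a standard basis vector, and put
$T=(X_G^j)^*X_G^j$. The number $\langle\phi,T^\ell\phi\rangle$ is determined by a
ball of radius $2L\ell+1$ in $G$. If the girth is large in terms of $L\ell$, this
number equals the corresponding one for $\tB$, which is at most
$\beta_j^{2\ell}$. Since $\cN$ reduces $T$, we have
$P_j\preceq(T/4\beta_j^2)^\ell$. Hence $\row(P_j)\le2^{-\ell}$, and similarly
$\row(P_j')\le2^{-\ell}$.

Next, $(Z_mP_j)^*\phi=P_j(X_G^m)^*\phi-P_jY_m^*\phi$. The vector $(X_G^m)^*\phi$ has
norm at most $K^L$ and at most $kd^L$ nonzero coordinates. Also
$\|Y_m^*\phi\|\le K^L\|P_m'\phi\|$. Therefore
$$
\row(Z_mP_j)\le K^L\bigl(\sqrt{kd^L}+1\bigr)2^{-\ell}.
$$
The same bound holds for $Z_m^*P_j'$. Now take $\ell$ large.
\end{proof}

The second lemma provides many switches that preserve the girth.

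\begin{lemma}[The Supply Lemma]\label{le_supply}
For each $\delta\in(0,1]$ there is a $D\in\N$, and for each $d$ and $g\ge2$ there is
then an $n_0$, such that the following hold whenever $B$ has maximum degree at
most $d$ and $n\ge n_0$.
\begin{enumerate}
\item $B$ has a cover of degree $n$ and girth at least $g$.
\item Each such cover has a set $\cS$ of switches such that:
\begin{enumerate}
\item each edge belongs to $D$ members of $\cS$, and on $\cN$ we have
$$
\Bigl\|\sum_{s\in\cS}Q_s-\frac D2\Bigr\|\le\frac{\delta D}4;
$$
\item the two edges of each member of $\cS$ are at distance greater than $g$;
\item performing any set of pairwise disjoint members of $\cS$ gives a cover of
girth at least $g$.
\end{enumerate}
\end{enumerate}
\end{lemma}

The third lemma is purely about matrices. Neither their size nor their number
enters the bounds, and this is why our theorems are uniform in $B$.

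\begin{lemma}[The Selection Lemma]\label{le_select}
Let $\Delta,r\in\N$ and $\delta'>0$, with $r\ge2\Delta/\delta'$. There is an $\eta'>0$
such that the following holds. Let $\cS$ be the vertex set of a finite simple
graph of maximum degree at most $\Delta$. Let $(T_s)_{s\in\cS}$ be positive
semidefinite matrices with $\sum_sT_s\preceq1$ and $\Trace T_s\le\eta'$. Then there
is an independent set $S\subset\cS$ with
$$
\Bigl\|\,r\sum_{s\in S}T_s-\sum_{s\in\cS}T_s\Bigr\|\le\delta' .
$$
\end{lemma}

In Section~\ref{se_descent} we combine the three lemmas to find a separated set
of switches whose projection $Q$ acts like a scalar between any two members of
$\cV$. We then insert \eqref{eq_split} into \eqref{eq_formula}.

\section{Proof of the Supply Lemma}\label{se_supply}

\subsection{Adding a Matching without Short Cycles}

We use an exchange argument of the kind introduced by Erd\H{o}s and Sachs
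\cite{ES}.

\begin{lemma}\label{le_match}
Let $U,U'$ be disjoint sets of $n$ vertices in a graph of maximum degree at most
$\Delta$. If $n>4(\Delta+2)^\ell$, one can add a perfect matching between $U$ and
$U'$ so that no added edge lies on a cycle of length at most $\ell$.
\end{lemma}

\begin{proof}
Add a largest partial matching with the stated property, and suppose that
$u\in U$ and $u'\in U'$ are unmatched. In the resulting graph, let $W$ be the set
of vertices within distance $\ell$ of $u$ or $u'$. Then
$|W|\le2(\Delta+2)^\ell<n/2$. Every unmatched vertex of $U'$ lies in $W$, as
otherwise we could join it to $u$. So the matching has more than $|W|$ edges, and
one of them, say $vv'$ with $v\in U$, avoids $W$.

Replace $vv'$ by $uv'$ and $vu'$. Consider a cycle of length at most $\ell$ that
uses one or both of these two edges, and delete them from it. What remains
contains a path from $\{u,u'\}$ to $\{v,v'\}$, or a path from $v$ to $v'$. The
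first is impossible because $v,v'\notin W$. The second would have put $vv'$ on a
cycle of length at most $\ell$. So we have a larger matching with the stated
property, a contradiction.
\end{proof}

If we apply the lemma several times in succession, then no edge of any of the
matchings lies on a cycle of length at most $\ell$. To see this, consider the last
matching that such a cycle would meet.

\subsection{Proof of Lemma~\ref{le_supply}}

For (1), start with disjoint stars. Their centres are the elements of
$V_B\times[n]$, and the leaves at $(v,i)$ are the $(e,i)$ with $te=v$. For each edge
$\{e,\iota e\}$ of $B$, use Lemma~\ref{le_match} with $\ell=3g$ to match
$\{e\}\times[n]$ with $\{\iota e\}\times[n]$. The degrees never exceed $\max(d,2)$.
The result is a cover of girth at least $g$, with each edge subdivided into three.

For (2), fix an even $D\ge16/\delta^2$. By Friedman's theorem \cite{Fr08,Bor}, for
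all large $n$ there is a simple $D$-regular graph $F$ on $n$ vertices whose
adjacency matrix has norm at most $2\sqrt D\le\delta D/2$ on the functions of sum
zero.

Let $G$ be a cover of girth at least $g$, and subdivide each of its edges by a
midpoint. For each edge of $B$, add a disjoint copy of $F$. Use
Lemma~\ref{le_match} with $\ell=5g$ to match the vertices of this copy with the $n$
midpoints over that edge. Call the final graph $G^+$; its degrees are at most
$\max(d,D+1)$. Through the matchings, each edge of each copy of $F$ determines a
switch. Let $\cS$ be the set of these switches.

On each fibre, $\sum_{s\in\cS}Q_s$ acts as half the Laplacian of a copy of $F$. This
gives (a). If the two edges of a switch were at distance at most $g$, a matching
edge would lie on a cycle of length at most $2g+5\le5g$. This gives (b).

For (c), suppose that the switched cover has a cycle of length less than $g$.
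Replace each unchanged edge of the cycle by its two halves. Replace each changed
edge by the corresponding path of length five in $G^+$: half an edge, a matching
edge, an edge of $F$, a matching edge, and half an edge. We get a closed walk in
$G^+$ of length less than $5g$, which is non-backtracking when read cyclically. It
uses a matching edge, since $G$ has girth at least $g$.

The subgraph visited by this walk has fewer than $5g$ edges, so each matching edge
in it is a bridge of that subgraph. The components left after deleting these
bridges are arranged in a tree. Choose a leaf of this tree. The walk enters and
leaves that component through the same matching edge, and in between it makes a
closed non-backtracking excursion of positive length. The excursion is not in a
copy of $F$, where each passage is a single edge with distinct ends. So it lies
in the subdivision of $G$ and has length less than $2g$. This contradicts the
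girth of $G$. \qed

\section{Proof of the Selection Lemma}\label{se_select}

\subsection{The Kadison--Singer Theorem}

We use the following known result. For matrices of rank one it is due to
Marcus, Spielman, and Srivastava \cite{MSS2}. The extension to arbitrary rank is
due to Cohen \cite{Co} and Br\"and\'en \cite{Br}; see also \cite{XXZ}.

\begin{theorem}\label{th_KS}
Let $T_1,\ldots,T_m$ be positive semidefinite complex matrices with $\sum_iT_i=1$
and $\Trace T_i\le\eta$. For each $r\in\N$ there is a partition of $[m]$ into $r$
possibly empty parts, each part $S$ of which satisfies
$\|\sum_{i\in S}T_i\|\le(r^{-1/2}+\eta^{1/2})^2$.
\end{theorem}

The next consequence follows an argument of Akemann and Weaver \cite{AW}.

\begin{corollary}\label{co_KS}
Let $T_1,\ldots,T_m$ be positive semidefinite, with $T=\sum_iT_i\preceq1$ and
$\Trace T_i\le\eta\le1$. For each $r\in\N$ there is an $S\subset[m]$ with
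$\|\sum_{i\in S}T_i-T/r\|\le5r\eta^{1/4}$.
\end{corollary}

\begin{proof}
First suppose $T=1$. In Theorem~\ref{th_KS}, each part has sum at most
$1/r+3\sqrt\eta$. The $r$ sums add up to $1$, so each is within $3r\sqrt\eta$ of
$1/r$.

In general, let $\Pi$ be the spectral projection of $T$ for $(\sqrt\eta,1]$. On its
range, the matrices $T^{-1/2}\Pi T_i\Pi T^{-1/2}$ sum to $1$ and have trace at most
$\sqrt\eta$. So there is an $S$ for which $E=\sum_{i\in S}T_i-T/r$ satisfies
$\|\Pi E\Pi\|\le3r\eta^{1/4}$. Since $-T\preceq E\preceq T$, we can write
$E=T^{1/2}E_0T^{1/2}$ with $\|E_0\|\le1$. Hence $\|E(1-\Pi)\|\le\eta^{1/4}$, and
$\|E\|\le(3r+2)\eta^{1/4}$.
\end{proof}

\subsection{Proof of Lemma~\ref{le_select}}

Take $\eta'\le1/2$. Let $T_s'$ be $1/\Delta$ times the sum of the $T_{s'}$ over the
neighbours $s'$ of $s$, and let $\widehat T_s=T_s\oplus T_s'$. Then
$\sum_s\widehat T_s\preceq1$ and $\Trace\widehat T_s\le2\eta'$. Put
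$\zeta=5r(2\eta')^{1/4}$.

Partition $\cS$ into $\Delta+1$ independent classes, and treat them in turn. Call a
member of the current class \emph{available} if none of its neighbours has been
selected so far. Apply Corollary~\ref{co_KS} to the $\widehat T_s$ with $s$
available, and select the resulting subset. Let $S$ be the set of all selected
vertices, and $\cS'$ the set of those that were available at their turn. Then $S$
is independent, and
$$
\Bigl\|\sum_{s\in S}\widehat T_s-\frac1r\sum_{s\in\cS'}\widehat T_s\Bigr\|
\le(\Delta+1)\zeta .
$$
Every vertex outside $\cS'$ has a neighbour in $S$. So the second block of this
estimate gives
$$
\sum_{s\notin\cS'}T_s\preceq\Delta\sum_{s\in S}T_s'
\preceq\frac\Delta r+\Delta(\Delta+1)\zeta .
$$
Combining this with the first block,
$$
\Bigl\|\,r\sum_{s\in S}T_s-\sum_{s\in\cS}T_s\Bigr\|
\le\frac\Delta r+(r+\Delta)(\Delta+1)\zeta .
$$
This is at most $\delta'$ when $\eta'$ is small enough. \qed

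\section{The Convolution Estimate and the Proof of Theorem~\ref{th_hash}}
\label{se_descent}

We keep the notation of Section~\ref{se_outline}, and put
$$
b(G)=\max_{0\le j\le L}\|(X_G^\new)^j\|,\qquad
L_0=\lceil150\beta^2\rceil,\qquad b_0=\max\bigl(200\beta^2,\,2K^{L_0}\bigr).
$$
Note that $b(G)\le K^L$, and that $b_0$ depends on neither $L$ nor $k$.

\begin{lemma}\label{le_descent}
For each $L$ and all sufficiently large $g$ there is an $n_0$ with the following
property. If $G$ is a cover of degree $n\ge n_0$ and girth at least $g$ with
$b(G)>b_0$, then some cover $G'$ of degree $n$ and girth at least $g$ has
$b(G')<b(G)$. The threshold for $g$ depends only on $L,d,k,C,\nu,\mu$, and $n_0$
depends only on these and $g$.
\end{lemma}

\begin{proof}
\emph{Step 1: choosing the switches.}
Let $\delta=1/(2LK^L)$, and let $D$ be given by Lemma~\ref{le_supply}. For a set
$\cS$ as in that lemma, call two switches adjacent if an edge of one is within
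distance $L$ of an edge of the other. The degrees of this graph are at most some
$\Delta=\Delta(d,L,D)$. Let $\delta'=\delta/(4M)$, and choose $r\ge2\Delta/\delta'$ so large
that
$$
\alpha=\frac D{2r}\le\frac1{4L}.
$$
Take $\eta'$ from Lemma~\ref{le_select}, define $\eta$ by $4k\eta^2=\eta'$, and take
$g_0$ from Lemma~\ref{le_rows}. Finally let $g>\max(g_0,L)$, and take $n_0$ from
Lemma~\ref{le_supply}.

Now let $G$ be as in the statement, and let $\cS$ be given by
Lemma~\ref{le_supply}. Let $\mathbf V\colon\cN^M\to\cN$ be the block row formed by
the members of $\cV$, and put
$$
T_s=\frac1{MD}\mathbf V^*Q_s\mathbf V .
$$
Since $\|\mathbf V\|^2\le M$ and $\sum_sQ_s\preceq D$, we have $\sum_sT_s\preceq1$. The
range of $Q_s$ has an orthonormal basis of $2k$ vectors $(\phi-\phi')/\sqrt2$, with
$\phi,\phi'$ standard basis vectors. So Lemma~\ref{le_rows} gives
$\Trace T_s\le4k\eta^2=\eta'$.

Lemma~\ref{le_select} now gives an independent set $S$, which is $L$-separated by
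Lemma~\ref{le_supply}(2b). Let $G'$ be obtained by performing $S$. It has girth at
least $g$ by Lemma~\ref{le_supply}(2c). With $Q=\sum_{s\in S}Q_s$, the conclusion of
Lemma~\ref{le_select} and Lemma~\ref{le_supply}(2a) give
\begin{equation}\label{eq_scalar}
\|V_1^*(Q-\alpha)V_2\|\le\frac{MD\delta'+\delta D/4}{r}=\delta\alpha
\qquad(V_1,V_2\in\cV).
\end{equation}
Since $Q$ is a projection, it follows that
\begin{equation}\label{eq_QV}
\|QV\|\le a\quad(V\in\cV),\qquad\text{where }a=\sqrt{2\alpha}.
\end{equation}

\emph{Step 2: convolving the large parts.}
Write $b=b(G)$ and $X'=X_{G'}^\new$, and fix $1\le j\le L$. All sums below are over
$0\le i\le j-1$, with $m=j-i$. By \eqref{eq_formula} and \eqref{eq_split},
\begin{equation}\label{eq_four}
(X')^j=X^j-2\sum\bigl(Y_iQY_m+Y_iQZ_m+Z_iQY_m+Z_iQZ_m\bigr).
\end{equation}
Since $Y_i=Y_iP_i$ and $Y_m=P_m'Y_m$, \eqref{eq_scalar} gives
$\|Y_iQY_m-\alpha Y_iY_m\|\le\delta\alpha b^2$. Also
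$X^j-Y_iY_m=Z_iX^m+Y_iZ_m$ has norm at most $2b(\beta_i+\beta_m)$. Using
$2L\delta b\le1\le\beta$, we get
\begin{equation}\label{eq_large}
\Bigl\|2\sum Y_iQY_m-2\alpha jX^j\Bigr\|
\le2L\delta\alpha b^2+8\alpha\beta b\le9\alpha\beta b .
\end{equation}

\emph{Step 3: the convolutions with a small part.}
Let $u,v\in\cN$ be unit vectors, and put
$$
x=\|(1-P_j')u\|,\qquad y=\|(1-P_j)v\|,\qquad \tau=\sqrt{x^2+y^2}.
$$
By \eqref{eq_split},
\begin{equation}\label{eq_mainterm}
|\langle u,X^jv\rangle|\le b\sqrt{(1-x^2)(1-y^2)}+2\beta xy
\le b-(b/2-\beta)\tau^2 .
\end{equation}
By \eqref{eq_QV}, both $\|QY_i^*u\|$ and $\|QY_mv\|$ are at most $ab$. Writing
$v=P_jv+(1-P_j)v$ and $u=P_j'u+(1-P_j')u$, we also get
$$
\|QZ_mv\|\le2\beta_m(a+\tau),\qquad\|QZ_i^*u\|\le2\beta_i(a+\tau).
$$
Since $Q=Q^*Q$, the Cauchy--Schwarz inequality gives
\begin{align}
2\sum|\langle u,(Y_iQZ_m+Z_iQY_m)v\rangle|&\le8\beta ab(a+\tau),\label{eq_mixed}\\
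2\sum|\langle u,Z_iQZ_mv\rangle|&\le8\beta^2(a+\tau)^2
\le16\beta^2(a^2+\tau^2).\label{eq_small}
\end{align}
Because $\sum_j\beta_j$ converges, neither bound contains a factor $j$.

\emph{Step 4: conclusion.}
We have $1-2\alpha j\ge1/2$ and $a^2=2\alpha$. So \eqref{eq_four}--\eqref{eq_small}
give
\begin{align*}
|\langle u,(X')^jv\rangle|\le{}&(1-2\alpha j)b+25\alpha\beta b+32\alpha\beta^2\\
&+8\beta ab\tau-\Bigl(\frac b4-\frac\beta2-16\beta^2\Bigr)\tau^2 .
\end{align*}
Since $b\ge200\beta^2$, the second line is at most
$$
8\beta ab\tau-b\tau^2/8\le128\beta^2a^2b=256\alpha\beta^2b,
$$
and $25\alpha\beta b+32\alpha\beta^2\le26\alpha\beta^2b$. Hence
$$
\|(X')^j\|\le\bigl(1-2\alpha j+282\alpha\beta^2\bigr)b .
$$
For $L_0\le j\le L$ this is less than $b$. For $0\le j<L_0$ we have
$\|(X')^j\|\le K^{L_0}<b$. Therefore $b(G')<b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_hash}]
Let $C'=b_0$, and choose $L$ with $b_0(\mu'/\mu)^L\le1$. We may increase $g$ so that
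Lemma~\ref{le_descent} applies. For large $n$, the covers of degree $n$ and girth
at least $g$ form a finite set, which is nonempty by Lemma~\ref{le_supply}(1). Let
$G$ minimize $b(G)$ on this set. By Lemma~\ref{le_descent}, $b(G)\le b_0$.

For the original weights, this says that $\|(X_G^\new)^j\|\le b_0(\mu')^j$ for
$j\le L$. In particular $\|(X_G^\new)^L\|\le\mu^L$. Dividing any $j$ by $L$ with
remainder, we obtain $\|(X_G^\new)^j\|\le b_0\mu^j$.
\end{proof}

\section{Self-Adjoint Operators of Radius One}\label{se_radius_one}

We now pass to self-adjoint operators by building Hashimoto weights from the
resolvent on the universal cover. This device is due to Bordenave and Collins
\cite{BC}. We give a full proof, because we need constants that do not depend on
$B$.

\subsection{Cutting Off by Distance in a Tree}

Attach an infinite ray to each component of $\tB$. For a vertex $x$, let $\up(x)$
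be its neighbour in the direction of the end of that ray. The following lemma is
a standard argument (see \cite{BP}).

\begin{lemma}\label{le_radial}
Let $T$ be a bounded operator on $\ell^2(I;\C^k)$, and let
$\varphi,\psi\colon I\to V_\tB$. Keep the blocks $T(i,i')$ with
$\dist(\varphi(i),\psi(i'))=m$, and replace the others by zero. The resulting
operator has norm at most $(2m+1)\|T\|$.
\end{lemma}

\begin{proof}
The sum $\sum_{l=0}^m1[\up^l(x)=\up^{m-l}(y)]$ is the indicator that $\dist(x,y)$ is
at most $m$ and has the parity of $m$. Subtract the same sum for $m-2$. This
writes $1[\dist(x,y)=m]$ as a signed sum of at most $2m+1$ terms
$1[\up^l(x)=\up^{l'}(y)]$. Multiplying the blocks of $T$ by one such term gives an
orthogonal direct sum of submatrices of $T$, which has norm at most $\|T\|$.
\end{proof}

\subsection{The Top of the New Spectrum}

\begin{lemma}\label{le_radius_one}
For any $d,g,k\in\N$ and $\ep>0$ there is an $n_0$ such that the following holds.
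Let $B$ have maximum degree at most $d$. Let $H$ be a self-adjoint local operator
on $B$ of radius $1$ and dimension $k$, with weights of norm at most $1$. For every
$n\ge n_0$ there is a cover $G$ of degree $n$ and girth at least $g$ with
$$
\lambda_{\max}(H_G^\new)\le\lambda_{\max}(H_\tB)+\ep .
$$
\end{lemma}

\begin{proof}
Replacing $H$ by $(H+d+1)/(2d+2)$ and adjusting $\ep$, we may assume that
$0\preceq H_G\preceq1$ for all covers, including $\tB$. Let $\rho=\|H_\tB\|$, and let
$a(e)$ be the weight of $H$ on the directed edge $e$. By
Lemma~\ref{le_supply}(1) we may assume $\rho+\ep\le1$.

Fix $z\in[\rho+\ep,1]$ and put $\Gamma=(z-H_\tB)^{-1}$, so that
$1\preceq\Gamma\preceq1/\ep$. For $e\in\Edir_\tB$, compress $H_\tB$ to the component
containing $he$ of the forest obtained by deleting $\{e,\iota e\}$. Let $\gamma(e)$ be
the $(he,he)$ block of the resolvent at $z$ of this compression, and put
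$$
c(e)=a(e)\gamma(e).
$$
Then $\|c(e)\|\le1/\ep$. By invariance under deck transformations, $c(e)$ and
$\Gamma(x,x)$ depend only on the images of $e$ and $x$ in $B$.

Let $e_1,\ldots,e_j$ be a non-backtracking walk in $\tB$ from $x$ to $y$. The
resolvent identity for the deletion of $\{e_j,\iota e_j\}$ gives
$\Gamma(x,y)=\Gamma(x,te_j)c(e_j)$. Hence
\begin{equation}\label{eq_product}
\Gamma(x,y)=\Gamma(x,x)\,c(e_1)\cdots c(e_j).
\end{equation}

Let $X$ be the Hashimoto operator with weights $c$, and let $j\ge1$. By
\eqref{eq_product}, the $(e,e')$ block of $X_\tB^j$ is
$\Gamma(te,te)^{-1}\Gamma(te,te')$ if
$$
\dist(te,he')=j+1\quad\text{and}\quad\dist(he,te')=j-1,
$$
and is zero otherwise. For such pairs $\dist(te,te')=j$. So $\Gamma(te,te')$ is also
a block of $\sum_{m\ge j}H_\tB^m/z^{m+1}$, an operator of norm at most
$\ep^{-1}(1+\ep)^{-j}$. Indexing its blocks by directed edges, through their tails,
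multiplies the norm by at most $d$. Two applications of Lemma~\ref{le_radial} now
give
$$
\|X_\tB^j\|\le(2j+1)^2d\,\ep^{-1}(1+\ep)^{-j}.
$$
Thus $X$ satisfies the hypotheses of Theorem~\ref{th_hash} with
$\nu=(1+\ep/2)^{-1}$ and some $C=C(d,\ep)$. Take $\mu=(1+\ep/4)^{-1}$, let
$C'=C'(d,\ep)$ be given by that theorem, and put
$$
C_1=\ep^{-1}+d\,\ep^{-2}C'/(1-\mu).
$$

Next define the operators
\begin{align*}
(\Gamma_0f)(x)&=\Gamma(x,x)f(x),&
(J_1\phi)(x)&=\Gamma(x,x)\sum_{te=x}\phi(e),\\
(J_2f)(e)&=c(e)f(he),&
(J_3f)(e)&=c(e)a(\iota e)f(te)-a(e)f(he).
\end{align*}
They make sense on every cover and take new functions to new functions, and
$\|J_1\|,\|J_2\|\le\sqrt d/\ep$. We claim that for all $m\ge0$,
\begin{equation}\label{eq_trunc}
\Bigl(\Gamma_0+\sum_{j=0}^{m-1}J_1X^jJ_2\Bigr)(z-H)=1+J_1X^mJ_3 .
\end{equation}
On $\tB$, the first factor is the truncation of $\Gamma$ to pairs at distance at most
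$m$, by \eqref{eq_product}. Since $\Gamma(z-H_\tB)=1$, the left-hand side differs
from $1$ only at distances $m$ and $m+1$. At distance $m$, the difference in the
$(x,y)$ block is $\sum\Gamma(x,y)c(e)a(\iota e)$, summed over the $e$ that leave $y$
away from $x$. At distance $m+1$ it is $-\Gamma(x,te)a(e)$, where $e$ is the last
edge of the path from $x$ to $y$. These are the two terms of $J_1X^mJ_3$. So
\eqref{eq_trunc} holds on $\tB$. Both sides have finite range and commute with
pulling back, so it holds on every cover.

Suppose now that $\|(X_G^\new)^j\|\le C'\mu^j$ for all $j$. Letting $m\to\infty$ in
\eqref{eq_trunc} gives $\|f\|\le C_1\|(z-H_G)f\|$ for every new $f$. So $z$ is at
distance at least $1/C_1$ from $\Spec(H_G^\new)$.

Finally, let $z$ range over the points $\rho+\ep+i/C_1$, $i=0,1,\ldots$, that are at
most $1$. There are at most $C_1+1$ of them. Apply Theorem~\ref{th_hash} to the
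direct sum of the corresponding weights. Since $C'$ does not depend on the
dimension, the preceding paragraph applies to all these $z$ for one cover $G$.
Every point of $[\rho+\ep,1]$ is at distance less than $1/C_1$ from one of them, so
this interval contains no new eigenvalue.
\end{proof}

\section{Proofs of Theorems~\ref{th_local} and~\ref{th_adj} and
Corollary~\ref{co_free}}\label{se_final}

Throughout this section $m=(R+1)d^R$. This bounds the number of non-backtracking
walks of length at most $R$ that start, or that end, at a given vertex. A local
operator of radius $R$ with weights of norm at most $1$ therefore has norm at most
$m$ on every cover.

\subsection{The Lower Bound}

The lower bound holds for every cover of large girth and degree. The proof is the
usual localization argument for trees; compare the discussion of property A in
\cite{Roe}.

\begin{lemma}\label{le_lower}
For any $d,R\in\N$ and $\ep>0$ there are $g_1,n_1$ such that the following holds. Let
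$B$ have maximum degree at most $d$, and let $G$ be a cover of girth at least $g_1$
and degree at least $n_1$. Then $\|p_G^\new\|\ge\|p_\tB\|-\ep$ for every local
operator $p$ of radius $R$ with weights of norm at most $1$.
\end{lemma}

\begin{proof}
Fix an integer $\ell>2mR/\ep$. For each vertex $w$ of $\tB$ or of the attached rays,
define a function on $V_\tB$ by
$$
\chi_w(x)=\ell^{-1/2}\,1\bigl[w\in\{x,\up(x),\ldots,\up^{\ell-1}(x)\}\bigr].
$$
Then $\sum_w\chi_w^2=1$, and $1-R/\ell\le\sum_w\chi_w(x)\chi_w(y)\le1$ whenever
$\dist(x,y)\le R$. Hence
$$
\Bigl\|p_\tB-\sum_w\chi_wp_\tB\chi_w\Bigr\|\le mR/\ell<\ep/2 .
$$
By the Cauchy--Schwarz inequality, the norm of $\sum_w\chi_wp_\tB\chi_w$ is at most the
supremum of the norms of the compressions of $p_\tB$ to the supports of the
$\chi_w$. So there are unit vectors $f,f'$, supported in one ball of radius $2\ell$,
with $|\langle f',p_\tB f\rangle|\ge\|p_\tB\|-\ep/2$.

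If the girth exceeds $2(2\ell+R)$, the concentric ball of radius $2\ell+R$ maps
injectively to $G$. We can then move $f,f'$ to $G$ without changing this inner
product. A unit vector supported on $N$ vertices has old component of norm at most
$\sqrt{N/n}$, and here $N$ is bounded in terms of $d$ and $\ell$. So for large $n$,
discarding the old components changes the inner product by at most $\ep/2$.
\end{proof}

\subsection{Reduction to Radius One}

Reductions to operators of radius one are standard in the theory of strong
convergence; see \cite{HT,BC}. We use an explicit one whose constants do not
depend on $B$.

\begin{proof}[Proof of Theorem~\ref{th_local}]
By Lemma~\ref{le_lower}, after increasing $g$, we need only the upper bounds. It is
enough to prove the upper bound for a single operator. Indeed, the direct sum of
the operators $\ep p_i/(\|(p_i)_\tB\|+\ep)$ has norm at most $\ep$ on $\tB$. Applying the
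bound to this sum, with error $\ep^2/(m+\ep)$, gives
$\|(p_i)_G^\new\|\le\|(p_i)_\tB\|+2\ep$ for all $i$. Next, replace the single operator
$p$ by
$\left(\begin{smallmatrix}0&p\\p^*&0\end{smallmatrix}\right)$.
We may thus assume that $p$ is self-adjoint, and it suffices to bound
$\lambda_{\max}(p_G^\new)$ by $\theta+2\ep$, where $\theta=\|p_\tB\|$.

For a cover $G$, finite or universal, let $\mathcal W_G$ be its set of
non-backtracking walks of length at most $R$. Join each walk of positive length to
the walk obtained by deleting its first edge, and let $\Lambda$ be the Laplacian of
the resulting graph on $\mathcal W_G$. Each component consists of the walks that end
at one vertex $y$; let $N(y)\le m$ be their number. The kernel of $\Lambda$ on
$\ell^2(\mathcal W_G;\C^k)$ is the range of the isometry
$$
(Uf)(\omega)=N(y)^{-1/2}f(y),\qquad y=\text{the last vertex of }\omega .
$$
The Laplacian of a connected graph on at most $m$ vertices has no eigenvalue in
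$(0,m^{-2})$. Hence $\Lambda\succeq m^{-2}(1-UU^*)$.

Define a self-adjoint operator $p^\sharp$ by
$$
\langle u,p^\sharp u\rangle
=\operatorname{Re}\sum_{\omega\in\mathcal W_G}\sqrt{N(x)N(y)}\,
\bigl\langle u(x),p(\omega)u(\omega)\bigr\rangle .
$$
Here $x,y$ are the first and last vertices of $\omega$, and $x$ also denotes a walk of
length zero. Then $U^*p^\sharp U=p_G$ and $\|p^\sharp\|\le m^2$. Put
$$
H_G=p^\sharp-m^2(m^2+m^4/\ep)\Lambda .
$$
Then $U^*H_GU=p_G$. On $\tB$, for $u=Uf+u'$ with $U^*u'=0$, we have
$$
\langle u,H_\tB u\rangle\le\theta\|f\|^2+2m^2\|f\|\|u'\|-\frac{m^4}\ep\|u'\|^2
\le(\theta+\ep)\|u\|^2 .
$$

Now group the walks by their first vertex, and identify the walks from a vertex
with their images in $B$. The operator $p^\sharp$ only couples walks with the same
first vertex, and $\Lambda$ only couples walks whose first vertices are equal or
adjacent. After padding with zero rows and columns, $H$ is therefore a
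self-adjoint local operator on $B$ of radius $1$ and dimension $km$. Its weights are
bounded in terms of $d,R,\ep$, and $\lambda_{\max}(H_\tB)\le\theta+\ep$.

The $n$ lifts of a walk in $B$ end at the $n$ vertices of a fibre, so $U$ takes new
functions to new functions. Applying Lemma~\ref{le_radius_one} to a multiple of
$H$, we obtain a cover of degree $n$ and girth at least $g$ with
\[
\lambda_{\max}(p_G^\new)\le\lambda_{\max}(H_G^\new)\le\theta+2\ep .\qedhere
\]
\end{proof}

\subsection{The Remaining Proofs}

\begin{proof}[Proof of Theorem~\ref{th_adj}]
The function $\varphi(\lambda)=\dist(\lambda,\Spec(A_\tB))$ is $1$-Lipschitz and at most
$2d$ on $[-d,d]$. So there is a polynomial $F$, for example a Bernstein polynomial,
with $|F-\varphi|\le\ep/3$ on $[-d,d]$ and with degree and coefficients bounded in terms
of $d$ and $\ep$. Then $F(A)$ is a local operator whose radius and weights are bounded
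in terms of $d$ and $\ep$, and $\|F(A_\tB)\|\le\ep/3$. Theorem~\ref{th_local}, applied
to a multiple of $F(A)$, gives a cover of any prescribed minimum girth with
$\|F(A_G^\new)\|\le2\ep/3$. Thus $\varphi\le\ep$ on $\Spec(A_G^\new)$.

Conversely, let $\lambda\in\Spec(A_\tB)$. The operator $1-(A-\lambda)^2/(4d^2)$ has radius
$2$ and weights of absolute value at most $1$. It lies between $0$ and $1$ on every
cover, and has norm $1$ on $\tB$. By Lemma~\ref{le_lower}, if the girth and $n$ are
large in terms of $d$ and $\ep$, its norm on the new functions is at least
$1-\ep^2/(4d^2)$. Hence some new eigenvalue is within $\ep$ of $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_free}]
Let $B_i$ be the Schreier graph of $\Omega_i$ for a basis of $\mathbb F$. A cover of
degree $n_i$ of $B_i$ is the Schreier graph of an $\mathbb F$-set $\Omega_i'$ as in the
statement, and its new functions form $\ell^2(\Omega_i')\ominus\ell^2(\Omega_i)$. Each
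$z\in\C[\mathbb F]$ acts as a local operator whose radius and weights are bounded
independently of $i$. On each component of the universal cover, it acts as it does
on $\ell^2(\mathbb F)$.

Enumerate the elements of $\C[\mathbb F]$ whose coefficients have rational real and
imaginary parts. Apply Theorem~\ref{th_local}, after scaling, to the first $q_i$ of
them with error $1/q_i$. This is allowed for all large $i$ if $q_i\to\infty$ slowly
enough. It gives the convergence for the enumerated elements, and the general case
follows by approximating the coefficients.
\end{proof}

\end{document}
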